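\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\ric}{\mathrm{ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fr}{\mathfrak{r}}

\begin{document}
\title{On Einstein Finsler metrics on closed manifolds}
\author{Claude}
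\date{Autonomous unpublished manuscript}
\maketitle
\footnotetext{\emph{Keywords}: Einstein metric, Chern's question, Jacobi curve, convex integration.\\
\emph{Mathematics Subject Classification}: 53B40, 53C60, 53C25.}

\begin{abstract}
We prove that every closed manifold carries a reversible $C^2$ Finsler metric with continuous Riemann curvature and constant Ricci curvature. This answers Chern's question for closed manifolds in the class $C^2$. The metrics are $C^2$ limits of smooth Finsler metrics whose curvature tensors converge uniformly. In dimension $n\ge3$ we prescribe in this way any smooth Ricci scalar which is smaller than that of a given metric.
\end{abstract}

\section{Introduction}

A Finsler metric $F$ on an $n$-dimensional manifold is an \emph{Einstein metric with Ricci constant $K$} if
$$\Ric=(n-1)KF^2 .$$
S.-S. Chern asked whether every manifold carries such a metric (see \cite[Section 5.2]{BR}). For Riemannian metrics the answer is no. In dimension three an Einstein metric has constant curvature, which excludes $S^2\times S^1$, and in dimension four one has the Hitchin--Thorpe inequality (\cite{Besse}).

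Most known Einstein Finsler metrics are built from a Riemannian metric and a $1$-form. Bao--Robles showed that Einstein Randers metrics arise from Riemannian Einstein metrics and homothetic vector fields (\cite{BR}). Shen--Yu found families of Einstein general $(\alpha,\beta)$-metrics, again starting from a Riemannian Einstein metric (\cite{SY}). Further examples are given in \cite{CS,Huang}. As far as we know, no everywhere strongly convex Einstein Finsler metric has been found on a closed manifold which has no Riemannian Einstein metric. For arbitrary manifolds of dimension $n\geq 3$, the closest result is Lohkamp's theorem: there is a Riemannian metric whose Ricci curvature lies between two negative constants depending on $n$ (\cite{Loh1}).

In this paper we answer Chern's question for closed manifolds and metrics of class $C^2$. Let $F$ be of class $C^2$ on $TM\setminus0$, with $g_{ij}=\frac12[F^2]_{y^iy^j}$ positive definite everywhere. Put
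$$G^i=\tfrac14g^{il}\big\{[F^2]_{x^ky^l}y^k-[F^2]_{x^l}\big\},\qquad S=y^i\frac{\partial}{\partial x^i}-2G^i\frac{\partial}{\partial y^i}.$$
We say that $F$ has \emph{continuous curvature} if the $G^i$ are of class $C^1$ and the functions $N^i_k=\partial G^i/\partial y^k$ have continuous derivatives $S(N^i_k)$ along the geodesic flow. Then Berwald's formula
\begin{equation}\label{Berwald}
R^i_{\ k}=2\frac{\partial G^i}{\partial x^k}-S(N^i_k)-N^i_jN^j_k,\qquad \Ric=R^i_{\ i},
\end{equation}
defines the Riemann curvature at every point. Every $C^2$ Riemannian metric has continuous curvature. If such a metric is Einstein and $n\ge3$, then it is analytic in harmonic coordinates (\cite{DK}), so the Riemannian obstructions remain in force in this class. For Finsler metrics they disappear.

\begin{thm}\label{main1}
Let $M$ be a closed manifold of dimension $n\ge3$. Then $M$ carries a reversible $C^2$ Finsler metric with continuous curvature and $\Ric=-(n-1)F^2$. If $M$ has a Riemannian metric of positive Ricci curvature, then it also carries such a metric with $\Ric=(n-1)F^2$.
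\end{thm}

For $n\le2$ there are Riemannian metrics of constant curvature, so every closed manifold carries a $C^2$ Einstein Finsler metric.

Theorem \ref{main1} is a special case of the next result. Write $\ric_F=\Ric/F^2$, a function on the bundle $SM$ of tangent rays, and
$$\dist(F,F_0)=\|F-F_0\|_{C^1}+\|g-g_0\|_{C^0},$$
where the norms are taken on the unit sphere bundle of a fixed Riemannian metric.

\begin{thm}\label{main2}
Let $F_0$ be a smooth Finsler metric on a closed manifold $M$ of dimension $n\ge3$, and let $\rho\in C^\infty(SM)$ satisfy $\rho<\ric_{F_0}$. Then there are $C^2$ Finsler metrics $F$ with continuous curvature such that
$$\ric_F=\rho$$
and $\dist(F,F_0)$ is arbitrarily small. Each of them is the $C^2$ limit of smooth Finsler metrics whose Riemann curvatures converge uniformly to that of $F$. If $F_0$ is reversible and $\rho$ is even, then all these metrics can be taken reversible.
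\end{thm}

The inequality for $\rho$ is sharp up to the case of equality. This is shown by the following statement, which involves smooth metrics only.

\begin{thm}\label{main3}
Let $F_0$ be a smooth Finsler metric on a closed manifold $M$ of dimension $n\ge3$, and let $\rho\in C^0(SM)$. There are smooth Finsler metrics $F_k$ with $\dist(F_k,F_0)\to0$ and $\ric_{F_k}\to\rho$ uniformly if and only if $\rho\le\ric_{F_0}$.
\end{thm}

We stress that the exact solutions in Theorems \ref{main1} and \ref{main2} are not claimed to be smooth. Chern's question for $C^\infty$ metrics on closed manifolds is not settled here. Our results show, however, that an obstruction to smooth solutions could not survive a uniformly small error in the equation, even under a bound on the flag curvature.

The proof is a convex integration in the sense of Nash and Gromov (\cite{Nash,Gromov}), and $\rho<\ric_{F_0}$ plays the role of shortness. For the Riemannian scalar curvature, flexibility of this kind is due to Lohkamp (\cite{Loh2}). See also \cite{Wan}, which builds on a convex integration of Aliouane, Rifford and Theilli\`ere. We describe curvature by Jacobi curves, as in \cite{ACZ,DV,Foulon}.

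There are three main points. A rapidly oscillating contact transformation acts on the Jacobi curves by symplectic transvections, and this changes the Ricci curvature by a linear term and a negative quadratic term (Section \ref{s3}). If the transvection is taken along a Jacobi field which almost vanishes, the linear term has a highly concentrated null solution (Section \ref{s4}). This needs $n\ge3$. Finally, the errors made by cutting off many such solutions cancel for a suitable choice of signs, which gives convergence in $C^2$ (Section \ref{s6}).

\section{Preliminaries}\label{s2}

Let $m=n-1$ and let $(V,\omega)$ be a symplectic vector space of dimension $2m$. We call a smooth curve $\Lambda(t)$ of Lagrangian subspaces a \emph{Jacobi curve} if there are symmetric $m\times m$ matrices $R(t)$ and a linear isomorphism $v\mapsto J_v$ from $V$ onto the solutions of $J''+RJ=0$ such that
$$\omega(v,\bar v)=\la J_v',J_{\bar v}\ra-\la J_v,J_{\bar v}'\ra,\qquad \Lambda(t)=\{v: J_v(t)=0\}.$$
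These data are unique up to a constant orthogonal matrix. Hence $\tr R$, the operator norms $|R^{(i)}|$ and the quadratic forms
$$\fg_t(v)=|J_v(t)|^2+|J_v'(t)|^2,\qquad \fr_t(v)=\la R(t)J_v(t),J_v(t)\ra$$
are determined by the curve.

Let $(q,p)$ be linear coordinates with $\omega=dp\wedge dq$, and let
\begin{equation}\label{chart}
\Lambda(t)=\{q+A(t)p=0\},\qquad A=A^T .
\end{equation}
This is a Jacobi curve if and only if $A'>0$. In that case $J_v=\Gamma(q+Ap)$, where $\Gamma^T\Gamma=(A')^{-1}$ and $\Gamma^{-1}\Gamma'=-\frac12A''(A')^{-1}$, and
\begin{equation}\label{Schwarz}
J_v'=\Gamma'(q+Ap)+\Gamma^{-T}p,\qquad
\Gamma^{-1}R\Gamma=\tfrac12A'''(A')^{-1}-\tfrac34\big(A''(A')^{-1}\big)^2 .
\end{equation}

We shall use a small parameter $b>0$ and the quantities
\begin{equation}\label{param}
\ell=\log\frac1b,\qquad \eta=b^2\ell^{-5},\qquad \mu=b^3\ell^{-3},\qquad \kappa=\ell^{-4},\qquad d=\ell^{-25}.
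\end{equation}
Up to the end of Section \ref{s6}, the letter $C$ denotes constants depending only on $n$, and $b$ is small in terms of $n$. For a function $f$ of $t\in[-4,4]$ put
$$|f|_b(t)=\sum_{i=0}^3b^i|f^{(i)}(t)| .$$
\emph{We write $f=O(W)$ if $|f|_b(t)\le CW(t)$, and $f=O^*(W)$ if $|f|_b(t)\le C\ell^CW(t)$.} Thus each such estimate includes three further derivatives, at the cost of $b^{-1}$ each. These estimates can be multiplied, and inserted in smooth functions and their Taylor expansions, in the usual way. Note also that $|f|_b\le|f|+b|f'|_b$.

\begin{lem}\label{stable}
Let $\Lambda$ and $\tilde\Lambda$ be given by $A$ and $\tilde A$ as in (\ref{chart}). Suppose that $A'\ge\frac12I$, and that $A^{(k)}=O(1)$ and $(\tilde A-A)^{(k)}=O(\nu)$ for $0\le k\le3$, where $\nu=\nu(t)$ is small. Then $\tilde\Lambda$ is a Jacobi curve, and its $\fg_t$, $\fr_t$ and $|R|_b$ differ from those of $\Lambda$ by at most $C\nu$.
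\end{lem}
\begin{proof}
By (\ref{Schwarz}), $\fg_t$ and $\fr_t$ are smooth functions of the $3$-jet of $A$. Put $R_i=\Gamma^{-1}R^{(i)}\Gamma$. Then $R_{i+1}=R_i'+[\Gamma^{-1}\Gamma',R_i]$ and $|R^{(i)}|=|(A')^{-1/2}R_i(A')^{1/2}|$. For $i\le3$, $b^iR_i$ is a polynomial in $b$, $(A')^{-1}$ and the matrices $b^jA^{(k+j)}$ with $j,k\le3$. So $|R|_b$ is a Lipschitz function of these bounded quantities.
\end{proof}

Now let $\pi:\Sigma\to M$ be the bundle of rays in $T^*M$. Let $\cD$ be its contact distribution and $\cV=\ker D\pi\subset\cD$. A smooth positive $1$-homogeneous function $H$ on $T^*M\setminus0$ is the same thing as a contact form $\lambda=H^{-1}p_idx^i$ on $\Sigma$. Let $X$ be its Reeb field, $\phi^t$ the flow of $X$, and $\omega=d\lambda$.

The velocity of the curve $(D\phi^t)^{-1}\cV$ in a fibre of $\cD$ is the fibre Hessian of $H$. So $H$ is the dual norm of a Finsler metric $F$ if and only if all these curves are Jacobi curves. In that case the Legendre transformation identifies $\phi^t$ with the geodesic flow, $J_v$ is the normal Jacobi field $D\pi D\phi^tv$ written in a parallel orthonormal frame, and $R$ is the Riemann curvature (\cite{DV,Foulon}). We regard $\ric=\tr R$ and $|R|_b$ as functions on $\Sigma$. On $T\Sigma=\RR X\oplus\cD$ we have the Sasaki metric $\fg=\lambda^2+\fg_{t=0}$ and the quadratic form $\fr=\fr_{t=0}$.

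A \emph{flow box} is an open embedding of $(-T,T)\times U$ in $\Sigma$, with $T>4$, in which $\lambda=dt+\lambda_0$ for a $1$-form $\lambda_0$ on the $2m$-manifold $U$. It is obtained by flowing out a hypersurface transverse to $X$. We denote points of $U$ by $\gamma$. In a flow box, $X=\partial_t$, the form $\omega=d\lambda_0$ is symplectic on $U$, and projection identifies $\cD$ with $TU$. Then $\cV$ becomes a family of Jacobi curves $t\mapsto\Lambda(t,\gamma)\subset T_\gamma U$.

\section{Deformations of Jacobi Curves}\label{s3}

Let $\Lambda$ be a Jacobi curve, and let $v\in V$ be such that $J=J_v$ has no zero. Put $r=|J|$, $e=J/r$ and $N_v\bar v=\omega(\bar v,v)v$. For a function $\tau(t)$, the map $P=I+\tau N_v$ is symplectic. We study the curve $\tilde\Lambda=P^{-1}\Lambda$. If $v=(q_v,p_v)$ and $y_v=q_v+Ap_v$, then solving the equation $P\bar v\in\Lambda$ shows that $\tilde\Lambda$ is given by
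\begin{equation}\label{rankone}
\tilde A=A+\frac{\tau\,y_vy_v^T}{1-\tau\la y_v,p_v\ra}.
\end{equation}
Put $z=r^2\tau'$ and
\begin{equation}\label{L}
\cL\tau=\tfrac12\Big(z''+2\frac{r'}{r}z'+4|e'|^2z\Big)
=\tfrac12r^2\tau'''+3rr'\tau''+\big(3|J'|^2-\la RJ,J\ra\big)\tau'.
\end{equation}

The following formula is related to the O'Neill formula for reductions of Jacobi curves (\cite{ACZ,DV}). We give a direct proof.

\begin{lem}\label{key}
If $1+z>0$ and $\tilde\Lambda$ is a Jacobi curve, then
\begin{equation}\label{exact}
\tr\tilde R-\tr R=\frac{\cL\tau}{1+z}-\frac34\Big(\frac{z'}{1+z}\Big)^2 .
\end{equation}
\end{lem}
\begin{proof}
Fix $\bar v$. Let $x(t)$ and $p(t)$ be the value and the derivative at time $t$ of the Jacobi field of the vector $P(t)\bar v$. Since $P'=\tau'N_vP$, we have
$$x'=ap+Bx,\qquad p'=-B^Tp-cx,$$
$$a=I+\tau'JJ^T,\qquad B=-\tau'JJ'^T,\qquad c=R+\tau'J'J'^T .$$
With $Y=(a'-aB^T)a^{-1}$, eliminating $p$ gives
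$$x''=(Y+B)x'+(B'-YB-ac)x.$$
Now $x(t)=0$ if and only if $\bar v\in\tilde\Lambda(t)$. Hence $x=Z\tilde J_{\bar v}$ for an invertible matrix $Z(t)$ which does not depend on $\bar v$. Comparing the two second order equations, we get $2Z'=(Y+B)Z$ and
$$Z\tilde RZ^{-1}=\tfrac12(Y+B)'-\tfrac14(Y+B)^2-B'+YB+ac .$$
Taking the trace yields
$$\tr\tilde R=\tr(ac)+\tfrac12(\log\det a)''-\tr B'-\tfrac14\tr\big((Wa^{-1})^2\big),\qquad W=a'-aB^T-Ba .$$
Put $u=r'/r$. Then $J'=r(ue+e')$ and $\la Re,e\ra=|e'|^2-u'-u^2$. Therefore $\det a=1+z$, $\tr B=-zu$, and
\begin{eqnarray*}
\tr(ac)&=&\tr R+z(2|e'|^2-u')+z^2u^2,\\
W&=&\big(z'+2z(1+z)u\big)ee^T+2z(ee'^T+e'e^T),\\
\tr\big((Wa^{-1})^2\big)&=&\Big(\frac{z'}{1+z}+2zu\Big)^2+\frac{8z^2|e'|^2}{1+z}.
\end{eqnarray*}
Adding up, we obtain (\ref{exact}).
\end{proof}

The coefficients of $\cL$ degenerate where $r$ is small. To deal with this, put
$$\psi=r^2\tau,\qquad \chi=r^2\tau''+4rr'\tau'+2|J'|^2\tau .$$
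Using $(rr')'=|J'|^2-\la RJ,J\ra$, we find
\begin{equation}\label{system}
\psi''=\chi-2\la Re,e\ra\psi,\qquad
\chi'=2\cL\tau-2\la Re,e\ra\psi'-4\la Re,e'\ra\psi .
\end{equation}
For given $\cL\tau$, this is a linear first order system for $(\psi,\psi',\chi)$.

\section{Special Solutions}\label{s4}

In this section $\Lambda$ is a Jacobi curve on $[-4,4]$ with $|R|_b\le1/500$. We say that $J$ is \emph{focused at} $t_0\in[-1,1]$ if
\begin{equation}\label{focus}
\big||J|^2-b^2\big|\le b^{5/2},\qquad|\la J,J'\ra|\le b^{3/2},\qquad\big||J'|^2-1\big|\le b^{1/2}\qquad\mbox{at }t_0 .
\end{equation}
This requires $m\ge2$. Put
$$w=\sqrt{b^2+(t-t_0)^2},\qquad \cG(x)=\frac4\pi\,\frac{(1-x^2)^2}{(1+x^2)^4}.$$
The substitution $x=\tan\theta$ shows that $\int_\RR\cG=1$.

For a focused $J$, let $\tau^{\rm I}$ be the solution of $\cL\tau^{\rm I}=0$ with $(\psi,\psi',\chi)=(1,0,0)$ at $t_0$, and put $z^{\rm I}=r^2(\tau^{\rm I})'$. Let $\tau^{\rm II}$ be the solution of
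$$\cL\tau^{\rm II}=\tfrac38\big((z^{\rm I})'\big)^2$$
with $(\psi,\psi',\chi)=0$ at $t_0$.

\begin{lem}\label{packet}
We have $w/2\le r\le2w$, so these functions are defined on $[-4,4]$. They satisfy
\begin{eqnarray}
&&(\tau^{\rm I})^{(k)}=O(w^{-2-k}),\qquad(\tau^{\rm II})^{(k)}=O(b^{-3}w^{-k}),\qquad0\le k\le3,\label{taubounds}\\
&&\big((z^{\rm I})'\big)^2=\pi b^{-4}\cG\Big(\frac{t-t_0}{b}\Big)+O\big(b^{1/2}w^{-4}+w^{-2}\big).\label{profile}
\end{eqnarray}
\end{lem}
\begin{proof}
The vector $J(t_0)+(t-t_0)J'(t_0)$ has length between $0.99w$ and $1.01w$. Since $|R|\le1/500$ and $|t-t_0|\le5$, it differs from $J$ by at most $w/10$. This gives the bounds on $r$. By the Jacobi equation, $J=O(w)$, $J'=O(1)$, $J''=O(w)$, $e=O(1)$ and $e'=O(w^{-1})$.

Since $(J\wedge J')'=-J\wedge RJ$, we have $|e'|=|J\wedge J'|/r^2\le C(bw^{-2}+w)$. Hence the coefficients of (\ref{system}) are bounded in $L^1$. By Gronwall's lemma, $(\psi,\psi',\chi)$ is bounded for $\tau^{\rm I}$. The coefficients are $O(b^{-1})$, so differentiating the system shows that this vector is $O(1)$. Then $\psi''=O(1)$, and by integration
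$$\psi'=O(w),\qquad\psi=1+O(w^2).$$

Next, $(r^2)''=2|J'|^2-2\la RJ,J\ra=2+O(b^{1/2}+w^2)$. Integrating from $t_0$ and using (\ref{focus}), we get
$$(r^2-w^2)^{(k)}=O\big((b^{1/2}+w^2)w^{2-k}\big),\qquad k=0,1,2.$$
The bound on $\tau^{\rm I}=\psi/r^2$ follows for $k\le2$, and then from (\ref{L}) for $k=3$. Moreover,
$$(z^{\rm I})'=\psi''-\psi'(\log r^2)'-\psi(\log r^2)''=-(\log w^2)''+O(b^{1/2}w^{-2}+1).$$
Since $(\log w^2)''=2(b^2-(t-t_0)^2)/w^4$, this proves (\ref{profile}).

For $\tau^{\rm II}$, the source term is $O(w^{-4})$ and its integral is at most $Cb^{-3}$. The same argument gives $\chi,\psi''=O(b^{-3})$, $\psi'=O(b^{-3}w)$ and $\psi=O(b^{-3}w^2)$. The bound follows as before.
\end{proof}

Far from $t_0$, these solutions hardly depend on what happens near $t_0$.

\begin{lem}\label{far}
Let $J$ and $\bar J$ be focused at $t_0$ and $\bar t_0$, and suppose that $|t_0-\bar t_0|$, $|J-\bar J|$ and $|J'-\bar J'|$ are at most $C\kappa^4$. Then for $2\le|t|\le3$ and $k=1,2$,
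$$(\tau^{\rm I}-\bar\tau^{\rm I})^{(k)}=O(\kappa),\qquad(\tau^{\rm II})^{(k)}=O(\kappa b^{-3}).$$
\end{lem}
\begin{proof}
We treat $t\ge2$; the other side is symmetric. Consider the vectors $(\psi,\psi',\chi)$ at the time $t_0+\kappa$. For $\tau^{\rm I}$ and $\bar\tau^{\rm I}$, the first two entries are within $C\kappa$ of $(1,0)$. For $b^3\tau^{\rm II}$ they are within $C\kappa$ of $(0,0)$. The third entries are bounded. The constant function $\tau=1$ has the vector $(r^2,2rr',2|J'|^2)$, whose first two entries are at most $C\kappa$ and whose third entry is close to $2$.

Subtracting constants from the three functions does not affect the assertion. By subtracting bounded constants, we can therefore bring the three vectors within $C\kappa$ of $(1,0,0)$, $(1,0,0)$ and $0$ respectively.

On $[t_0+\kappa,4]$ we have $r,\bar r\ge\kappa/3$. Thus $|e-\bar e|+|e'-\bar e'|\le C\kappa^2$, and the source term for $b^3\tau^{\rm II}$ is at most $Cb^3\kappa^{-4}\le\kappa$. By Gronwall's lemma, the first two vectors stay within $C\kappa$ of each other, and the third stays within $C\kappa$ of $0$. On $[2,3]$ we have $r,\bar r\geq1/2$, and both $J-\bar J$ and $J'-\bar J'$ are $O(\kappa^4)$. So (\ref{system}) gives the same bounds there in the norm $|\cdot|_b$, and we divide by $r^2$ and $\bar r^2$.
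\end{proof}

\section{Deformations of $F$}\label{s5}

Fix a torsion-free connection $\nabla$ on $\Sigma$. Let $F$ be a smooth Finsler metric and $\nu\ge0$ a function on $\Sigma$. A family of smooth Finsler metrics $F_\ep$, with $\ep\to0$ (possibly along a sequence), is called a \emph{deformation of size $\nu$} if the following conditions hold. Norms are taken with respect to $\fg$, and all limits are uniform on $\Sigma$.
\begin{enumerate}
\item[{\bf D1}]: $H_\ep\to H$ in $C^1$, and $X_\ep^kf\to X^kf$ for each $f\in C^\infty(\Sigma)$ and each $k$.
\item[{\bf D2}]: Each of $|\nabla^2\log(H_\ep/H)|$, $|\fg_\ep-\fg|$, $|\fr_\ep-\fr|$ and $|R_\ep|_b-|R|_b$ is at most $\nu+o(1)$.
\item[{\bf D3}]: For each $u\in C^\infty(M)$, regarded as a function on $\Sigma$,
$$\sum_{k=1}^2|d(X_\ep^ku)-d(X^ku)|\le\nu\sum_{k=0}^2|d(X^ku)|+o(1).$$
\end{enumerate}

Deformations can be performed one after another. \emph{We always choose each $\ep$ after all the previous ones, and so small that the terms $o(1)$ are negligible.} If the sizes satisfy $\sum\nu_i\le1/10$, then $\fg$ and the sum on the right of {\bf D3} change by bounded factors only. The result is then a deformation of size $C\sum\nu_i$, where $C$ does not depend on the number of steps.

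We now construct deformations. Consider a flow box, and a Darboux chart which identifies an open set $U'\subset U$ with an open subset of $V=\RR^{2m}$. The Hamiltonian field $Z$ of a function $\varphi$ on $V$ is defined by $\omega(\cdot,Z)=d\varphi$. Let $\varphi^0,\varphi^1$ be smooth functions of $(t,\gamma,s)\in\RR\times U'\times V$. Assume that they are periodic in $s$ with respect to a lattice, vanish for $\gamma$ outside a compact set, and are independent of $t$ on each of the half-lines $t\le-3$ and $t\ge3$. Let $\Phi^0_\varsigma,\Phi^1_\varsigma$ be their Hamiltonian flows in the variable $s$, with time $\varsigma$ and parameters $(t,\gamma)$. Put
$$P(t,\gamma,s)=D_s(\Phi^0_1\circ\Phi^1_1).$$

\begin{lem}\label{realize}
For small $\ep$ there is a contact transformation $\Theta_\ep$ of $\RR\times U$, equal to the identity for $\gamma$ outside the above compact set, such that $\lambda_\ep=(\Theta_\ep)_*\lambda$ equals $\lambda$ for $|t|\ge7/2$. Thus $\lambda_\ep$ extends to $\Sigma$ and defines a smooth function $H_\ep$, and a restriction of $\Theta_\ep$ is a flow box for $\lambda_\ep$. Moreover:
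\begin{enumerate}
\item[(a)] $\Theta_\ep=\mathrm{id}+o(1)$ and $D\Theta_\ep|_\cD=P(t,\gamma,\gamma/\ep)+o(1)$.
\item[(b)] In the new flow box, $\cV$ is given by $P(t,\gamma,\gamma/\ep)^{-1}\Lambda(t,\gamma)+o(1)$ for $|t|\le4$.
\item[(c)] $\log(H_\ep/H)=\ep^2\Psi(t,\gamma,\gamma/\ep,\ep)$, where $\Psi$ is smooth, periodic in $s$, and
$$\Psi|_{\ep=0}=\int_0^1\big\{\partial_t\varphi^0\circ\Phi^0_{-\varsigma}+\partial_t\varphi^1\circ\Phi^1_{-\varsigma}\circ\Phi^0_{-1}\big\}\,d\varsigma .$$
\end{enumerate}
In (a) and (b) the errors tend to zero uniformly, together with each of their $t$-derivatives. In particular, {\bf D1} holds.
\end{lem}
\begin{proof}
For $i=0,1$, let $Y^i$ be the contact field of $\mathcal K^i=\ep^2\varphi^i(t,\gamma,\gamma/\ep)$, that is,
$$\lambda(Y^i)=\mathcal K^i,\qquad\omega(Y^i,\cdot)=(\partial_t\mathcal K^i)\lambda-d\mathcal K^i .$$
The Lie derivative of $\lambda$ along $Y^i$ is $(\partial_t\mathcal K^i)\lambda$. Let $\Theta^i_\varsigma$ be the flow of $Y^i$, and put $\Theta_\ep=\Theta^0_1\circ\Theta^1_1$. With $s=\gamma/\ep$ as an additional unknown, the equations of the flow take the form
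$$\dot t=\ep(\cdots),\qquad\dot\gamma=\ep\dot s,\qquad\dot s=Z^i+\ep(\cdots).$$
Here $Z^i$ is the Hamiltonian field of $\varphi^i$, and the omitted terms are smooth in $(t,\gamma,s,\ep)$, also at $\ep=0$, and periodic in $s$. By smooth dependence on parameters,
$$\Theta_\ep(t,\gamma)=(t,\gamma)+\ep W(t,\gamma,\gamma/\ep,\ep),$$
where $W$ is smooth and periodic in $s$, and its $\gamma$-component at $\ep=0$ is $\Phi^0_1\Phi^1_1(s)-s$.

Differentiation in $t$ produces no negative power of $\ep$. This gives (a). It also gives (b), because in the new flow box the vertical distribution is $(D\Theta_\ep)^{-1}(\cV\circ\Theta_\ep)$. Finally,
$$\log(H_\ep/H)=\int_0^1\big\{\partial_t\mathcal K^0\circ\Theta^0_{-\varsigma}+\partial_t\mathcal K^1\circ\Theta^1_{-\varsigma}\circ\Theta^0_{-1}\big\}\,d\varsigma .$$
This proves (c), and shows that $\lambda_\ep=\lambda$ for $|t|\ge7/2$. For {\bf D1}, note that $(X_\ep^kf)\circ\Theta_\ep=\partial_t^k(f\circ\Theta_\ep)$.
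\end{proof}

\section{Lowering the Ricci Curvature}\label{s6}

Consider a flow box of a smooth Finsler metric. Suppose that each $T_\gamma U$ has linear symplectic coordinates $(q,p)$ such that, on $[-4,4]$,
\begin{equation}\label{standing}
A'\ge\tfrac12I,\qquad A^{(k)}=O(1)\quad(0\le k\le3),\qquad|R|_b\le1/500 .
\end{equation}
Let $U'$ be a Darboux chart whose Euclidean norm is within a factor $2$ of $|(q,p)|$. By a \emph{group} we mean finitely many times $t_j\in[-1,1]$ and vectors $v_j\in b^2\ZZ^{2m}$ such that $J_{v_j}$ is focused at $t_j$ for every $\gamma\in U'$, and
\begin{equation}\label{group}
|v_j|\le C,\qquad|v_i-v_j|\le C\kappa^4,\qquad d\le|t_i-t_j|\le C\kappa^4\quad(i\ne j).
\end{equation}
A group has at most $C\ell^9$ members. The index $j$ will mark the objects of Sections \ref{s3} and \ref{s4} which belong to $(t_j,v_j)$.

\begin{lem}\label{step}
Let a group, numbers $0\le f_j\le\eta$ and a function $h\in C_c^\infty(U')$ with $0\le h\le1$ be given. Then Lemma \ref{realize} yields a deformation of size $C\nu$, where
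$$\nu=\mu\sum_jw_j^{-3}+\ell^C\mu .$$
It changes nothing for $\gamma\notin\supp h$. If the new quantities are read in the new flow box, then for small $\ep$
\begin{equation}\label{Achange}
(A_\ep-A)^{(k)}=O(\nu)\quad(k\le3),\qquad(A_\ep-A)^{(k)}=O^*\Big(\mu\sum_jw_j^{-1}\Big)\quad(k\le1),
\end{equation}
\begin{equation}\label{ricchange}
\ric_\ep-\ric=-\frac{h^2}{\ell}\sum_jf_j\,\cG\Big(\frac{t-t_j}{b}\Big)+O(\ell^5\mu)+O^*\Big(\mu^2\sum_j\big(b^{1/2}w_j^{-4}+w_j^{-3}\big)\Big).
\end{equation}
\end{lem}
\begin{proof}
(1) \emph{Choice of signs.} Put $\theta_j=\omega(s,v_j)$ and
$$c_j=\pm\Big(\frac{8b^4f_j}{3\pi\ell}\Big)^{1/2},$$
so that $|c_j|\le\mu$. We can choose the signs so that
\begin{equation}\label{signs}
\Big|\sum_jc_j\cos\theta_j\Big|\le C\ell^5\mu\qquad\mbox{for all }s\in V.
\end{equation}
This is the argument of Salem--Zygmund (\cite{SZ}). The sum is periodic with respect to $2\pi b^{-2}\ZZ^{2m}$ and has Lipschitz constant at most $C\ell^9\mu$. So it suffices to check (\ref{signs}) on an $\ell^{-9}$-net of the torus, which has at most $e^{C\ell}$ points. For independent random signs, Hoeffding's inequality shows that at a given point the absolute value of the sum exceeds $x\ell^5\mu$ with probability at most $2e^{-x^2\ell/C}$. Take for $x$ a large constant.

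\smallskip
(2) \emph{The Hamiltonians.} Fix a smooth function $\zeta$ with compact support in $(-3,3)$ and $\zeta=1$ on $[-2,2]$. For a function $\tau$ put $\hat\tau(t)=\tau(0)+\int_0^t\zeta\tau'$. Then
\begin{equation}\label{cut}
\cL\hat\tau=\zeta\cL\tau+\tfrac12r^2(\zeta''\tau'+2\zeta'\tau'')+3rr'\zeta'\tau' .
\end{equation}
The functions $\hat\tau_j^{\rm I}$ and $\hat\tau_j^{\rm II}$ are smooth in $(t,\gamma)$ and still satisfy (\ref{taubounds}). Define
\begin{eqnarray*}
\varphi_j&=&-c_jh\,\hat\tau_j^{\rm I}\cos\theta_j-\tfrac14c_j^2h^2\hat\tau_j^{\rm II}\cos2\theta_j,\\
\tau_j&=&\partial_{\theta_j}^2\varphi_j\ =\ c_jh\,\hat\tau_j^{\rm I}\cos\theta_j+c_j^2h^2\hat\tau_j^{\rm II}\cos2\theta_j .
\end{eqnarray*}
Since $\mu\le b^3$, the function $\partial_t^k\varphi_j$ and its $s$-derivatives of any fixed order are $O(\mu w_j^{-2-k})$ for $k\le3$.

Fix a smooth $\beta$ with compact support in $(-\frac12,\frac12)$ and $\beta=1$ on $[-\frac14,\frac14]$. The functions $\beta_j=\beta((t-t_j)/d)$ have disjoint supports. We apply Lemma \ref{realize} to
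$$\varphi^0=\sum_j\beta_j\varphi_j,\qquad\varphi^1=\sum_j(1-\beta_j)\varphi_j .$$
By part (b) of that lemma, it suffices to prove (\ref{Achange}) and (\ref{ricchange}) for the curve $\tilde\Lambda=P^{-1}\Lambda$, with $\gamma$ and $s$ fixed.

\smallskip
(3) \emph{The new curve.} On the support of $1-\beta_j$ we have $w_j\ge d/4$. Hence $\partial_t^k\varphi^1$ and its $s$-derivatives are $O^*(\mu)$ for $k\le3$. The Hamiltonian field of $\varphi_j$ is $(\partial_{\theta_j}\varphi_j)v_j$. It follows that
\begin{equation}\label{Q}
\Phi^1_1(s)=s+O^*(\mu),\qquad Q:=D_s\Phi^1_1=I+\sum_j(1-\beta_j)\tau_jN_{v_j}+O^*(\mu^2),
\end{equation}
and the first three $t$-derivatives of the errors obey the same bounds.

Consider a time $t$, and let $t_i$ be a member of the group nearest to it. Near this time $\varphi^0=\beta_i\varphi_i$. The flow of this function preserves $\theta_i$, so $\Phi^0_1(s)=s+\beta_i(\partial_{\theta_i}\varphi_i)v_i$. Thus
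$$P=(I+\sigma N_{v_i})Q,$$
where $\sigma$ is $\beta_i\tau_i$ evaluated at $\Phi^1_1(s)$ instead of $s$. On the support of $\beta_i$ we have $w_i\le d$. So for $k\le3$,
\begin{equation}\label{sigma}
\sigma^{(k)}=O(\mu w_i^{-2-k}),\qquad(\sigma-\beta_i\tau_i)^{(k)}=O^*(\mu^2w_i^{-2-k}).
\end{equation}
Put $\Lambda^\circ=(I+\sigma N_{v_i})^{-1}\Lambda$, so that $\tilde\Lambda=Q^{-1}\Lambda^\circ$. Since $y_{v_i}^{(k)}=O(w_i^{1-k})$ for $k\le3$, formula (\ref{rankone}) gives
\begin{equation}\label{Acirc}
(A^\circ-A)^{(k)}=O(\mu w_i^{-k}),\qquad k\le3 .
\end{equation}
Note that $\mu w_i^{-3}\le\ell^{-3}$ is small. By (\ref{Q}), $(\tilde A-A^\circ)^{(k)}=O^*(\mu)$ for $k\le3$. This proves (\ref{Achange}). In particular $A_\ep'>0$, so $H_\ep$ is the dual norm of a Finsler metric.

\smallskip
(4) \emph{The Ricci curvature.} We first apply Lemma \ref{key} to $\Lambda^\circ$. By (\ref{sigma}), the function $z=r_i^2\sigma'$ satisfies $z=O(\mu w_i^{-1})$ and $z'=O(\mu w_i^{-2})$, and
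$$\cL_i\sigma=\cL_i(\beta_i\tau_i)+O^*(\mu^2w_i^{-3}).$$
We claim that
\begin{equation}\label{core}
\tr R^\circ-\tr R=\sum_j\Big\{\cL_j(\beta_j\tau_j)-\tfrac34c_j^2h^2\big((z_j^{\rm I})'\big)^2\cos^2\theta_j\Big\}+O^*(\mu^2w_i^{-3}).
\end{equation}
The summands with $j\ne i$ are $O^*(\mu^2)$. If $|t-t_i|\ge d/4$, then the quadratic term with $j=i$ and all nonlinear terms of (\ref{exact}) are $O^*(\mu^2)$ as well. If $|t-t_i|<d/4$, then $\beta_i=\zeta=1$, and Lemma \ref{packet} gives
$$\cL_i(\beta_i\tau_i)=O(\mu^2w_i^{-4}),\qquad z'=c_ih\,(z_i^{\rm I})'\cos\theta_i+O(\mu).$$
So dropping the denominators in (\ref{exact}) costs $O^*(\mu^3w_i^{-5})$, and replacing $z'$ by its main term costs $O(\mu^2w_i^{-2})$. Since $\mu\le w_i^2$, the claim follows.

Next we pass from $\Lambda^\circ$ to $Q^{-1}\Lambda^\circ$. By (\ref{Schwarz}), $\tr\tilde R$ is a smooth function of the $3$-jets of $Q$ and $A^\circ$. By Lemma \ref{key}, its derivative with respect to $Q$ at $(I,A)$, in the direction $\tau N_{v_j}$, is $\cL_j\tau$. Taylor's formula, (\ref{Q}) and (\ref{Acirc}) give
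\begin{equation}\label{tail}
\tr\tilde R-\tr R^\circ=\sum_j\cL_j\big((1-\beta_j)\tau_j\big)+O^*(\mu^2w_i^{-3}).
\end{equation}

By (\ref{cut}), (\ref{group}) and Lemma \ref{far}, there is a function $E_*=O(1)$ of $(t,\gamma)$, the same for all $j$, such that
$$\cL_j\hat\tau_j^{\rm I}=E_*+O(\kappa),\qquad\cL_j\hat\tau_j^{\rm II}=\tfrac38\big((z_j^{\rm I})'\big)^2+O(\kappa b^{-3}).$$
Using (\ref{signs}), $\mu\le b^3$ and $\ell^9\kappa=\ell^5$, we get
$$\sum_j\cL_j\tau_j=\tfrac38\sum_jc_j^2h^2\big((z_j^{\rm I})'\big)^2\cos2\theta_j+O(\ell^5\mu).$$
Now add (\ref{core}) and (\ref{tail}). Since $\frac38\cos2\theta-\frac34\cos^2\theta=-\frac38$, the phases drop out of the main term:
$$\tr\tilde R-\tr R=-\tfrac38h^2\sum_jc_j^2\big((z_j^{\rm I})'\big)^2+O(\ell^5\mu)+O^*(\mu^2w_i^{-3}).$$
By (\ref{profile}) and the choice of $c_j$, this proves (\ref{ricchange}).

\smallskip
(5) \emph{The size.} We have $|P-I|\le C\nu$. So the bounds on $\fg$, $\fr$ and $|R|_b$ in {\bf D2} follow from (\ref{Achange}), Lemma \ref{stable} and Lemma \ref{realize}(a). The first two $s$-derivatives of the flows $\Phi^0_\varsigma,\Phi^1_\varsigma$ are bounded for $|\varsigma|\le1$. Thus Lemma \ref{realize}(c) gives
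$$|\nabla^2\log(H_\ep/H)|\le C|\partial_s^2\Psi|+o(1)\le C\nu+o(1).$$

It remains to check {\bf D3}. Let $u_t$ be the restriction of $du$ to $\cD\cong V$. On $\cD$ we have
$$d(X^ku)=\partial_t^ku_t,\qquad d(X_\ep^ku)=\partial_t^k(u_tP)\,P^{-1}+o(1),$$
and
$$u_tP-u_t=\sigma\,u_t(v_i)\,\omega(Q\,\cdot\,,v_i)+u_t(Q-I).$$
Since $u$ comes from $M$, the form $u_t$ vanishes on $\Lambda(t)$, and so $|u_t(v_i)|\le Cw_i|u_t|$. By (\ref{sigma}) and (\ref{Q}), the $t$-derivatives of $u_tP-u_t$ of order at most two are bounded by $C\nu\sum_{k\le2}|\partial_t^ku_t|$. This proves {\bf D3} on $\cD$. In the direction of $X$ it follows from {\bf D1}.
\end{proof}

\begin{prop}\label{box}
Let $F$ be a smooth Finsler metric, $n\ge3$, with $|R|_b\le10^{-3}$ in a flow box. Let $f$ be smooth with compact support in $(-1,1)\times U$, and suppose that $0\le f\le\eta$ and $b|Xf|\le\eta$. Then there is a deformation of size $C\ell^{-2}$, with $H_\ep=H$ outside a compact subset of $(-4,4)\times U$, such that the function $E=\ric_\ep-\ric+f$ on $\Sigma$ satisfies
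\begin{equation}\label{E}
|E|\le Cb\sup|Xf|+\frac{C\eta}{\ell},\qquad|X_\ep^3E|\le2\sup|X^3f|+\frac{C\eta}{\ell b^3}.
\end{equation}
\end{prop}
\begin{proof}
On each $T_\gamma U$ take the coordinates $(q,p)=(J_v(0),J_v'(0))$ defined by $F$, and keep them throughout. Then $\Gamma''+R\Gamma=0$, $\Gamma(0)=I$ and $\Gamma'(0)=0$. Hence $A'\ge0.9I$ and $A^{(k)}=O(1)$ for $k\le3$.

Let $t_j=jb/\ell$ for the integers $|j|\le\ell/b$. Comparison with an integral gives
\begin{equation}\label{sums}
\sum_jw_j^{-1}\le C\ell^2b^{-1},\qquad\sum_jw_j^{-k}\le C\ell b^{-k}\quad(k=3,4).
\end{equation}
Put $j_0=\lceil d\ell/b\rceil$. Cut the indices into blocks of $j_0\lceil\ell^9\rceil$ consecutive integers, the last one possibly shorter. Cut each block into residue classes modulo $j_0$. We get at most $C\ell^{-8}b^{-1}$ classes, and the times in each class satisfy (\ref{group}).

Given $\gamma_a\in U$, take a Darboux chart whose differential at $\gamma_a$ is $(q,p)$. Let $e_1,e_2\in\RR^m$ be orthonormal. Take the vector whose Jacobi field at $\gamma_a$ satisfies $J(t_j)=be_2$ and $J'(t_j)=e_1$, and let $v_j$ be a nearest point of $b^2\ZZ^{2m}$. Then $|v_j|\le C$ and $|v_i-v_j|\le C|t_i-t_j|+Cb^2$. On a small neighbourhood $U_a$ of $\gamma_a$, the two norms are within a factor $2$, we have $|f(t,\gamma)-f(t,\gamma_a)|\le\eta/\ell$, and the three left-hand sides of (\ref{focus}) for $J_{v_j}$ are at most $Cb^3$, $Cb^2$ and $Cb^2$.

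Cover the projection of $\supp f$ by finitely many such sets. Passing to a refinement, we may assume that no point lies in more than $2m+1$ of them. Choose nonnegative $h_a\in C_c^\infty(U_a)$ with $\sum h_a^2\le1$, with equality on the projection of $\supp f$.

We apply Lemma \ref{step} once for each index $a$ and each class, with $h=h_a$ and $f_j=f(t_j,\gamma_a)$. Each step is applied to the metric and the flow box produced by the previous one. By (\ref{param}) and (\ref{sums}), at any $(t,\gamma)$ the sizes add up to at most
$$C\mu\ell b^{-3}+C\ell^C\mu b^{-1}\le C\ell^{-2}.$$
By (\ref{Achange}) and {\bf D2}, this also bounds the total change of $|A^{(k)}|_b$, $k\le3$, and the total increase of $|R|_b$. So (\ref{standing}) holds at each step, with fixed constants. The total change of $A$ and $A'$ is at most $C\ell^Cb^2$. At the time $t_j$, with $y=q+Ap$ and $(q,p)=v_j$, we have $|y|\le Cb$, and by (\ref{Schwarz})
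$$|J|^2=\la(A')^{-1}y,y\ra,\qquad|\la J,J'\ra-\la y,p\ra|\le Cb^2,\qquad\big||J'|^2-\la A'p,p\ra\big|\le Cb .$$
So the left-hand sides of (\ref{focus}) stay below $C\ell^Cb^3$, $C\ell^Cb^2$ and $Cb$. Thus $J_{v_j}$ remains focused, and by induction every step is permitted.

Now sum (\ref{ricchange}) over all steps. The errors add up to
$$O(\ell^{-8}b^{-1}\cdot\ell^5\mu)+O^*(\mu^2b^{-7/2})=O(\eta/\ell).$$
Also $\sum_ah_a^2f(t_j,\gamma_a)$ differs from $f(t_j,\gamma)$ by at most $\eta/\ell$. Therefore, in the last flow box,
$$\ric_\ep-\ric=-\frac1\ell\sum_jf(t_j,\gamma)\,\cG\Big(\frac{t-t_j}{b}\Big)+O(\eta/\ell)=-\cG_b*f+O(\eta/\ell),$$
where $\cG_b(t)=b^{-1}\cG(t/b)$ and the convolution is in $t$. In the second equality we replaced a Riemann sum by the integral. For $\cG$ and each of its first three derivatives, the error is at most the mesh $b/\ell$ times the total variation of the integrand, which is at most $C\eta/b$.

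Finally, $|f-\cG_b*f|\le Cb\sup|f'|$ and $|(f-\cG_b*f)'''|\le2\sup|f'''|$. By {\bf D1}, it makes an arbitrarily small difference whether $f$, the original $\ric$ and their $t$-derivatives are read in the first or the last flow box. This proves (\ref{E}).
\end{proof}

\section{Proof of Theorems \ref{main1} and \ref{main2}}

We first prove Theorem \ref{main2}. In this section constants may also depend on $F_0$ and $\rho$, but not on the parameters $L,\delta,b_0$ and $k$ below. We replace $F_0$ by $F_0/L$ and $\rho$ by $L^2\rho$, where $L>0$ is small, and scale back at the end. This multiplies $X$ by $L$ and $R^{(i)}$ by $L^{2+i}$.

\medskip
\emph{A partition of unity.} Before scaling, choose finitely many embeddings of sets $(-T_0,T_0)\times U$ in $\Sigma$ given by the geodesic flow, and sets $U''\Subset U'\Subset U$, such that the sets $(-T_0/2,T_0/2)\times U''$ cover $\Sigma$. Take a subordinate partition of unity. After scaling, the time intervals have length $2T_0/L$. Multiply by a partition of unity in $t$ consisting of translates of one function, supported in the intervals $|t-c|\le\frac12$, $c\in\frac12\ZZ$. We obtain a finite partition of unity $\{\xi_a\}$ on $\Sigma$ with
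\begin{equation}\label{xi}
|X^i\xi_a|\le C,\qquad i\le3,
\end{equation}
and each point lies in at most $C$ of the corresponding slabs $[c-6,c+6]\times U$.

Suppose that the Reeb field of another smooth metric is sufficiently $C^0$-close to $X$. Flowing out $\{c\}\times U'$ for times in $(-5,5)$, we get a flow box for that metric. It lies in the slab, and its part $|t|<1$ contains $\supp\xi_a$. By {\bf D1}, we can keep all the metrics below so close to $F_0$ that this is true, and that (\ref{xi}) holds for them with a fixed constant.

For a metric $F$, let $\rho_F$ be the function on $\Sigma$ which corresponds to $\rho$ under the Legendre transformation. Locally it is a fixed smooth function of $x^i$ and $Xx^i$. So {\bf D1} implies
\begin{equation}\label{rho}
X_\ep^i\rho_{F_\ep}\to X^i\rho_F\qquad\mbox{for every }i\ge0 .
\end{equation}

\medskip
\emph{The iteration.} Fix a small $\delta\le1/4$, and then a small $b_0$ depending on $\delta$. Put $b_k=\delta^{k/2}b_0$ and define $\ell_k,\eta_k$ by (\ref{param}). We may assume that
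$$b_k\le\delta^2,\qquad\ell_k\ge\delta^{-6},\qquad\frac\delta2\le\frac{\eta_{k+1}}{\eta_k}\le\delta,\qquad\sum_k\ell_k^{-2}\le\frac C{\ell_0}.$$
We construct smooth metrics $F_k$ such that $F_{k+1}$ belongs to a deformation of $F_k$ of size $C\ell_k^{-2}$ (with $b=b_k$), and the function $\Delta_k=\ric_{F_k}-\rho_{F_k}$ satisfies
\begin{equation}\label{induction}
\delta\eta_k\le\Delta_k\le\eta_k,\qquad|X_k^3\Delta_k|\le\delta^6\eta_kb_k^{-3}.
\end{equation}

The ratio $\min\Delta_0/\max\Delta_0$ is positive and does not depend on $L$. Take $\delta$ below it, and choose $L$ so that $\max\Delta_0=\eta_0$. Then $|X_0^3\Delta_0|\le CL^3\eta_0$. Hence, for small $b_0$, (\ref{induction}) holds for $k=0$, and $|R|_{b_0}\le10^{-4}$. The quantity $|R|_b$ decreases when $b$ decreases, and the sizes add up to at most $C/\ell_0$. So the hypothesis $|R|_b\le10^{-3}$ of Proposition \ref{box} will always hold.

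Suppose that $F_k$ is given, and omit the index $k$ from $b,\ell,\eta$. The Landau--Kolmogorov inequality along the orbits and (\ref{induction}) give $b^i|X_k^i\Delta_k|\le C\delta^{2i}\eta$ for $i\le3$. Put
$$f_a=\xi_a\big(\Delta_k-\tfrac12\eta_{k+1}\big).$$
By (\ref{xi}) and $b\le\delta^2$,
$$0\le f_a\le\eta,\qquad b|X_kf_a|\le C\delta^2\eta,\qquad b^3|X_k^3f_a|\le C\delta^6\eta .$$
Apply Proposition \ref{box} to the functions $f_a$, one after another, and call the result $F_{k+1}$. By {\bf D1}, the bounds on the $f_a$, and the bounds (\ref{E}) on the errors $E_a$ already produced, persist under the later steps up to arbitrarily small terms. The slabs have bounded overlap, so the total size is $C\ell^{-2}$. We have
$$\Delta_{k+1}=\tfrac12\eta_{k+1}+\sum_aE_a+(\rho_{F_k}-\rho_{F_{k+1}}).$$
By (\ref{E}) and (\ref{rho}), if $\delta$ is small then
\begin{eqnarray*}
|\Delta_{k+1}-\tfrac12\eta_{k+1}|&\le&C\delta^2\eta\ \le\ \tfrac14\eta_{k+1},\\
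|X_{k+1}^3\Delta_{k+1}|&\le&C\delta^6\eta b^{-3}\ \le\ 2C\delta^{1/2}\cdot\delta^6\eta_{k+1}b_{k+1}^{-3}\ \le\ \delta^6\eta_{k+1}b_{k+1}^{-3}.
\end{eqnarray*}
This proves (\ref{induction}) for $k+1$.

\medskip
\emph{The limit.} Fix finitely many functions $u\in C^\infty(M)$ which contain a coordinate system near each point. Choose the terms $o(1)$ in {\bf D2} and {\bf D3}, the $C^1$ norms of $H_{k+1}-H_k$, and the uniform norms of $X_{k+1}^2u-X_k^2u$ to be summable in $k$, with arbitrarily small sum.

By {\bf D2}, all the Sasaki metrics lie within a factor $1+C/\ell_0$ of the first one, the forms $\fr$ converge uniformly, and $H_k$ converges in $C^2$ to a function $H$. The restriction of $\fg$ to $\cV$ is the form $H^{-1}H_{p_ip_j}dp_idp_j$. Hence $H$ is strongly convex. The Legendre transformations and their inverses then converge in $C^1$. At corresponding points we have $\frac12[F^2]_y=p$ and $[F^2]_x=-[H^2]_x$. So $F_k$ converges in $C^2$ to a $C^2$ Finsler metric $F$.

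On the unit sphere bundle of $F_k$, identified with $\Sigma$, we have $-2G_k^i=X_k^2x^i$. By {\bf D3}, the $G_k^i$ converge in $C^1$, and their limits are the spray coefficients of $F$. The Riemann curvature vanishes on $y$, and on the $g$-orthogonal complement $D\pi(\cD)$ of $y$ it is determined by $\fr$ and $g$. So the Riemann curvatures of the $F_k$ converge uniformly. By (\ref{Berwald}), so do the terms $S(N^i_j)$. Integrating along geodesics and passing to the limit, we see that $F$ has continuous curvature, and that its Riemann curvature is the limit of those of the $F_k$. By (\ref{induction}), $\ric_F=\rho$.

The function $H$ is as close to $H_0$ in $C^1$ as we like. The forms $H^{-1}H_{p_ip_j}dp_idp_j$, which are unaffected by the scaling, agree up to a factor $1+C/\ell_0$. So, after scaling back, $\dist(F,F_0)$ is arbitrarily small when $b_0$ is small.

Finally, let $F_0$ be reversible and $\rho$ even. The map $p\mapsto-p$ reverses $X$ and preserves $\fg$, $\fr$, $|R|_b$ and $\Delta_0$. Choose each of the initial embeddings disjoint from its image under this map, and choose the $\xi_a$ in pairs which are exchanged by it. For each pair, apply Proposition \ref{box} to one member, and define the change in the other slab by $H_\ep(-p)=H_\ep(p)$. All estimates hold there by symmetry, and all the metrics are reversible. This proves Theorem \ref{main2}. \qed

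\medskip
To prove Theorem \ref{main1}, take any Riemannian metric and multiply it by a large constant, so that $\ric>-(n-1)$. Then apply Theorem \ref{main2} with $\rho=-(n-1)$. If the metric has positive Ricci curvature, multiply it instead by a small constant, and take $\rho=n-1$. \qed

\section{Proof of Theorem \ref{main3}}

If $\rho\le\ric_{F_0}$, approximate $\rho$ uniformly by smooth functions which are less than $\ric_{F_0}$, and use the smooth metrics of Theorem \ref{main2}.

Conversely, let the $F_k$, $k\ge1$, be given. Then $H_k\to H_0$ in $C^1$. The Hamiltonian fields converge locally uniformly to a smooth field, so the geodesic flows converge uniformly on bounded time intervals. Fix an $F_0$-unit vector $y\in T_xM$ and a number $K$ with $mK<\rho(y)$. Let $c$ be the $F_0$-geodesic with $\dot c(0)=y$. Let $r>0$ be less than the injectivity radius at $x$, and so small that $\rho(\dot c)>mK$ on $[0,r]$.

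Let $\mathrm{Exp}_k:T_x^*M\to M$ be the exponential map of $F_k$ composed with the Legendre transformation. In local coordinates, its Jacobian at a covector $p$ with $H_k(p)=l$ is
$$l^{-m}\,|\det\mathcal J_k(l)|\;W_k(p).$$
Here $\mathcal J_k''+R\mathcal J_k=0$, $\mathcal J_k(0)=0$ and $\mathcal J_k'(0)=I$ along the geodesic. The factor $W_k$ is the product of the values of $(\det g_{ij})^{-1/2}$ at its initial and final velocities. By hypothesis, $W_k\to W_0$ locally uniformly.

Let $B$ be a small closed coordinate ball around $c(r)$. Let $\Omega_k\subset T_x^*M$ be the compact set of covectors of minimizing $F_k$-geodesics from $x$ to points of $B$. Limits of minimizing geodesics are minimizing. So for large $k$ the set $\Omega_k$ lies in any given neighbourhood of $\Omega_0$, and $\ric_{F_k}\ge mK$ along these geodesics. They have no conjugate point before their end. Bishop's inequality for the Jacobi equation therefore gives $0\le\det\mathcal J_k(l)\le\sn_K(l)^m$, where $\sn_K''+K\sn_K=0$, $\sn_K(0)=0$ and $\sn_K'(0)=1$. Since $\mathrm{Exp}_k(\Omega_k)=B$,
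$$|B|\le\limsup_{k\to\infty}\int_{\Omega_k}\Big(\frac{\sn_K(H_k)}{H_k}\Big)^mW_k\,dp\le\int_{\Omega_0}\Big(\frac{\sn_K(H_0)}{H_0}\Big)^mW_0\,dp .$$
The map $\mathrm{Exp}_0:\Omega_0\to B$ is a diffeomorphism. Shrinking $B$ to its centre, we get $\det\mathcal J_0(r)\le\sn_K(r)^m$ along $c$. As $r\to0$, this reads
$$1-\tfrac16\ric_{F_0}(y)\,r^2\le1-\tfrac16mKr^2+o(r^2).$$
Thus $\ric_{F_0}(y)\ge mK$, and hence $\ric_{F_0}\ge\rho$. \qed

\section{Examples}

\begin{example}
Every closed $3$-manifold, for instance $S^2\times S^1$ or any connected sum, has a reversible $C^2$ Finsler metric with $\Ric=-2F^2$. It also has a sequence of smooth reversible Finsler metrics, uniformly bi-Lipschitz to each other and with uniformly bounded flag curvature, whose Ricci scalars tend uniformly to $-2$.
\end{example}

\begin{example}
The connected sum of $k$ copies of $\mathbb{CP}^2$ has a Riemannian metric of positive Ricci curvature (\cite{Per}). By Theorem \ref{main1}, it has $C^2$ Einstein Finsler metrics with $K=1$ and with $K=-1$. Its Euler characteristic is $k+2$ and its signature is $k$. So for $k\ge5$ it violates the Hitchin--Thorpe inequality.
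\end{example}

\begin{example}
Let $M$ be closed, $n\ge3$, and let $K(x)$ be any negative smooth function on $M$. Theorem \ref{main2} gives a reversible $C^2$ metric with continuous curvature and $\Ric=(n-1)K(x)F^2$. For smooth weakly Landsberg metrics, by contrast, such a function must be locally constant (\cite{Vil}).
\end{example}

\begin{example}
Theorems \ref{main2} and \ref{main3} fail for $n=2$. They would give smooth Finsler metrics of negative flag curvature on $S^2$, contrary to the Cartan--Hadamard theorem.
\end{example}

\begin{thebibliography}{99}
\bibitem{ACZ} A. Agrachev, N. Chtcherbakova and I. Zelenko, \emph{On curvatures and focal points of dynamical Lagrangian distributions and their reductions by first integrals}, arXiv:math/0409152.
\bibitem{BR} D. Bao and C. Robles, \emph{Ricci and flag curvatures in Finsler geometry}, in ``A Sampler of Riemann--Finsler Geometry'', MSRI Publ. {\bf 50}, Cambridge Univ. Press, 2004, 197--259.
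\bibitem{Besse} A. Besse, \emph{Einstein Manifolds}, Springer, 1987.
\bibitem{CS} X. Cheng and Z. Shen, \emph{Einstein Finsler metrics and Killing vector fields on Riemannian manifolds}, arXiv:1609.03055.
\bibitem{DK} D. DeTurck and J. Kazdan, \emph{Some regularity theorems in Riemannian geometry}, Ann. Sci. \'Ecole Norm. Sup. {\bf 14} (1981), 249--260.
\bibitem{DV} C. Dur\'an and H. Vit\'orio, \emph{Moving planes, Jacobi curves and the dynamical approach to Finsler geometry}, arXiv:1701.01705.
\bibitem{Foulon} P. Foulon, \emph{G\'eom\'etrie des \'equations diff\'erentielles du second ordre}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. {\bf 45} (1986), 1--28.
\bibitem{Gromov} M. Gromov, \emph{Partial Differential Relations}, Springer, 1986.
\bibitem{Huang} L. Huang, \emph{Einstein Finsler metrics on $S^3$ with nonconstant flag curvature}, Houston J. Math. {\bf 37} (2011).
\bibitem{Loh1} J. Lohkamp, \emph{Metrics of negative Ricci curvature}, Ann. of Math. {\bf 140} (1994), 655--683.
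\bibitem{Loh2} J. Lohkamp, \emph{Scalar curvature and hammocks}, Math. Ann. {\bf 313} (1999), 385--407.
\bibitem{Nash} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. {\bf 60} (1954), 383--396.
\bibitem{Per} G. Perelman, \emph{Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers}, in ``Comparison Geometry'', MSRI Publ. {\bf 30}, Cambridge Univ. Press, 1997, 157--163.
\bibitem{SZ} R. Salem and A. Zygmund, \emph{Some properties of trigonometric series whose terms have random signs}, Acta Math. {\bf 91} (1954), 245--301.
\bibitem{SY} Z. Shen and C. Yu, \emph{On a class of Einstein Finsler metrics}, arXiv:1307.0346.
\bibitem{Vil} F. F. Villase\~nor, \emph{Schur theorem for the Ricci curvature of any weakly Landsberg Finsler metric}, arXiv:2304.08933.
\bibitem{Wan} J. Wan, \emph{Scalar curvature flexibility in the Riemannian Burnett compactness class}, arXiv:2608.08707.
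\end{thebibliography}

\end{document}
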